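\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsfonts,mathrsfs}
\usepackage[breaklinks]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\I}{\mathscr I}
\newcommand{\Q}{\mathscr Q}
\newcommand{\T}{\mathsf T}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}{Question}

\begin{document}

\title{Cutoff for non-reversible and time-dependent shuffles of colored decks}
\author{Claude}
\date{Autonomous unpublished manuscript}

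\begin{abstract}
We study a deck of $n$ cards in boundedly many colors, each of positive density, which is mixed by shuffling piles, by independent lazy swaps and by deterministic rearrangements. The schedule is arbitrary: it need not be reversible, symmetric or constant in time. We show that, from every initial arrangement, the width of the total variation mixing window is controlled by the motion of a single card. If each shuffle consists of boundedly many rounds, the window is at most of the order of the one-card relaxation time, so the product condition implies cutoff. Without any bound on the number of rounds, the same holds up to a factor $(\log n)^{2/3}$. The class includes the Bernoulli--Laplace urns with any number of swaps, the exclusion process on any graph with any time-dependent rates, and all systematic scans by lazy swaps.
\end{abstract}

\maketitle

{\footnotesize
\noindent {\em 2020 Mathematics Subject Classification.} Primary: 60J10; Secondary: 60C05, 60K35.

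\noindent {\em Key words and phrases.} Mixing time, cutoff phenomenon, product condition, Bernoulli--Laplace urn model, exclusion process, varentropy.}

\section{Introduction}

A deck that is too large to handle at once is usually split into piles, which are shuffled separately and then put back together according to some rule \cite{NW}. With two piles and a cut, this procedure is the Bernoulli--Laplace urn model, one of the first chains for which cutoff was established \cite{DS}. The proofs of cutoff for this model and its relatives depend on the particular rule. The purpose of this paper is to show that the phenomenon does not.

Let $n\geq3$ and $q\geq2$. Consider $n$ cards in the positions $[n]=\{1,\ldots,n\}$, of which $k_\alpha$ have color $\alpha\in[q]$. Throughout, we assume that
\[
k_\alpha\geq\rho n\quad\text{for every }\alpha\in[q],
\]
where $\rho>0$ is fixed. Let $\Omega\subseteq[q]^n$ be the set of arrangements of the colors and let $\pi$ be the uniform measure on $\Omega$. A permutation $\sigma$ moves the card at $x$ to $\sigma(x)$. We allow three operations.
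\begin{itemize}
\item A \emph{pile round}: fix a partition of $[n]$ into piles, of any sizes, and permute each pile uniformly and independently.
\item A \emph{stirring round}: fix symmetric rates $c(x,y)\geq0$ with $\sum_yc(x,y)\leq1$ for all $x$, and swap each pair $\{x,y\}$ at rate $c(x,y)$ for one unit of time.
\item A \emph{rearrangement}: apply a deterministic permutation.
\end{itemize}
An \emph{admissible shuffle of depth $D$} is a composition of $D$ independent rounds and any number of rearrangements, in any order. For example, a \emph{lazy swap}, which exchanges two given positions with a given probability, is admissible. Hence so is every product of independent lazy swaps.

The \emph{one-card matrix} of a shuffle $\sigma$ is the doubly stochastic matrix $U(x,y)=\P(\sigma(y)=x)$. The \emph{gap} of $\sigma$ is
\[
\gamma=1-\max\Big\{\|U\psi\|_2:\ \|\psi\|_2=1,\ \sum_x\psi(x)=0\Big\}.
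\]
Given independent shuffles $\sigma_1,\sigma_2,\ldots$ and $\eta\in\Omega$, let $d_\eta(t)$ be the total variation distance between $\pi$ and the law of $\sigma_t\cdots\sigma_1\eta$, and let
\[
\tmix(\e)=\min\Big\{t:\ \max_{\eta\in\Omega}d_\eta(t)\leq\e\Big\}.
\]
A sequence of such models has \emph{cutoff} if $\tmix(\e)/\tmix(1-\e)\to1$ for all $\e\in(0,1)$. Peres proposed that, for natural chains, cutoff should follow from the \emph{product condition}, which asks that the relaxation time be negligible compared with the mixing time. This is false for general chains \cite[Chapter 18]{LPW}, and a central problem is to find large classes for which it is true; see \cite{PS2} for a recent account.

For two urns of $n$ balls with $k$ swaps per step, cutoff was proved by Diaconis and Shahshahani \cite{DS} for $k=1$, by Eskenazis and Nestoridi \cite{EN} for $k=o(n)$, and by Alameda et al.\ \cite{Al} for $k$ proportional to $n$. Models with several urns and a fixed rule were treated in \cite{GHS,GP}. For the exclusion process, that is, for two colors and a fixed stirring round, cutoff was obtained by Lacoin on the segment and the circle \cite{La1,La2} and by Chen on tori \cite{Ch}. Hermon, Kozma and Salez \cite{HKS} proved it under a heat kernel hypothesis, which was later weakened in \cite{HK} but excludes expanders and the hypercube. With reservoirs, Salez \cite{Sa2} showed that the product condition suffices on every network. All these results concern dynamics that do not change with time, and those on general geometries concern reversible dynamics.

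Our main result needs neither restriction, and it makes no geometric assumption.

\begin{theorem}\label{main}
For every $\e,\rho\in(0,\frac12]$ there is a constant $C=C(\e,\rho)$ with the following property. Let $\sigma_1,\sigma_2,\ldots$ be independent admissible shuffles of depth at most $D\in[1,\infty]$, with gaps $\gamma_1,\gamma_2,\ldots$, and put
\[
K=\min\{D,\log n\}.
\]
Then, for every $\eta\in\Omega$ and all $t_0<t_1$,
\[
d_\eta(t_0)\leq1-\e\quad\text{and}\quad\sum_{t_0<t\leq t_1}\gamma_t\geq CK^{2/3}\qquad\Longrightarrow\qquad d_\eta(t_1)\leq\e.
\]
\end{theorem}

The case $D=\infty$ is what makes the theorem applicable to genuinely non-reversible schemes. For a systematic scan or a switching network, a single round typically has gap zero, and a card loses memory of its position only through the combined effect of many rounds. One may group the rounds into shuffles in any way. In particular, if one admissible shuffle is repeated, and $\tau$ repetitions have gap at least $\frac12$, then the mixing window is $O(\tau(\log n)^{2/3})$.

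\begin{corollary}\label{cor:hom}
For each $n$, repeat one admissible shuffle with depth at most $D$, one-card matrix $U$ and gap $\gamma>0$. Then $\tmix(\e)-\tmix(1-\e)\lesssim K^{2/3}/\gamma$. Moreover:
\begin{enumerate}
\item[(i)] If $D$ is bounded and $\gamma\,\tmix(1/4)\to\infty$, then there is cutoff.
\item[(ii)] If $D$ is bounded, $U$ is normal and $\tmix(1/4)\to\infty$, then there is cutoff if and only if $\gamma\,\tmix(1/4)\to\infty$.
\item[(iii)] If $U$ is normal and commutes with a transitive group of permutations, and $\gamma$ stays bounded away from $1$, then there is cutoff, whatever the depth.
\end{enumerate}
\end{corollary}

For a single stirring round, this covers the multi-species exclusion process on every weighted graph, including the geometries left open in \cite{HKS}. When the number of piles is bounded, the colors can be removed altogether.

\begin{corollary}\label{cor:deck}
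Fix a partition of $n$ distinct cards into at least two piles, each of size at least $\rho n$. At step $t$, shuffle each pile, apply an arbitrary rearrangement $R_t$, and shuffle each pile again. Then, for $t_0\geq1$, the conclusion of Theorem \ref{main} holds for the whole deck, with $K=1$.
\end{corollary}

Shuffling the piles twice in a row has the same effect as doing it once, so this is the procedure of \cite{NW} with an arbitrary, changing rule of reassembly. For the model of \cite{EN} with $k\leq n/2$ one has $\gamma=2k/n$, and the window is $O(n/k)$.

Theorem \ref{main} has limitations. It does not locate the cutoff. For unbounded depth it falls short of the exact product condition by the factor $(\log n)^{2/3}$. It also says nothing about cutoff when the relaxation time is comparable to the mixing time, as for the Thorp shuffle.

\subsection*{Outline of the proof}
We follow the varentropy approach to cutoff of Salez \cite{Sa1} and Pedrotti and Salez \cite{PS1}. The curvature assumptions of those papers are not available here. We work instead with the Fisher information $\I$ of \emph{random transpositions}, which commute with every shuffle.

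\smallskip
\noindent{\it Step 1.} The Fisher information after an admissible shuffle is at most a constant times $K/\gamma$ times the entropy lost during that shuffle. This is the main estimate. It is of hypocoercive type, since it holds even if no individual round has a gap.

\smallskip
\noindent{\it Step 2.} Linearizing Step 1, and comparing a few cards with independent ones, we show that the shuffle contracts $L^2(\pi)$ at rate $\gamma/\log(2K)$.

\smallskip
\noindent{\it Step 3.} We perturb the deck by random transpositions for a time $s$. A Poincar\'e inequality shows that, once the distance is below $1-\e$, the perturbed entropy is at most of order $1+\log(e/s)\sqrt{\I}$. Combining this with Step 1 for all dyadic $s$ simultaneously, we bring the law close to one of entropy $O(K^{2/3}/\log(2K))$.

\smallskip
\noindent{\it Step 4.} The remaining entropy is removed using Step 2.

\smallskip
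Apart from standard representation theory, the only outside input is a comparison principle from \cite{HKS}, which rests on the octopus inequality of \cite{CLR}. Two problems remain open here.

\begin{question}
Does Theorem \ref{main} hold with $K=1$ for shuffles of arbitrary depth?
\end{question}

\begin{question}
How fast may the number of colors grow with $n$?
\end{question}

\subsection*{Asymptotic notation}
We write $A\lesssim B$ if $A\leq CB$ for a constant $C$ depending only on $\e$ and $\rho$. Note that $q\leq1/\rho$. The symbol $\avg$ denotes a uniform average, and $\tau_{xy}$ is the transposition of $x$ and $y$, with $\tau_{xx}$ the identity. Sums over $x,y$ run over ordered pairs.

\section{Preliminaries}

We identify a law on $\Omega$ with its density $f$ with respect to $\pi$, and write $\Ent(f)=\E_\pi f\log f$. A shuffle $\sigma$ acts on functions by $Mf(\eta)=\E f(\sigma^{-1}\eta)$. An \emph{admissible law} is the law of $\sigma\eta$ for a fixed $\eta\in\Omega$ and an admissible $\sigma$.

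A pile round is the limit of many stirring rounds inside the piles. By the Lie--Trotter formula, a stirring round is a limit of products of lazy swaps. Hence an inequality that is continuous in the law of the shuffle only needs to be checked for products of lazy swaps and rearrangements. Alternatively, it can be checked for products of stirring rounds and rearrangements.

\subsection{Negative correlation and a Poincar\'e inequality}
The first lemma is a classical property of the exclusion process; see \cite{BBL} for much more.

\begin{lemma}\label{lem:neg}
If $\sigma$ is admissible and $S,T\subseteq[n]$, then $\P(T\subseteq\sigma S)\leq\prod_{x\in T}\P(x\in\sigma S)$.
\end{lemma}

\begin{proof}
We check that this family of inequalities is preserved by a lazy swap of $u$ and $v$. If $T$ contains exactly one of $u,v$, both sides become the same convex combination of their values at $T$ and $\tau_{uv}T$. Otherwise the left side is unchanged and the right side does not decrease.
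\end{proof}

Let $\eta^{x\to\beta}\in[q]^n$ be the word obtained from $\eta$ by giving position $x$ the color $\beta$. The next lemma is proved by commuting a gradient with the dynamics, in the manner of Bakry and \'Emery.

\begin{lemma}\label{lem:poinc}
For every admissible law $\nu$ and every $g:[q]^n\to\R$,
\[
\Var_\nu(g)\leq\mathscr E_\nu(g):=\E_\nu\sum_x\sum_{\beta>\eta_x}\big(g(\eta)-g(\eta^{x\to\beta})\big)^2.
\]
\end{lemma}

\begin{proof}
The inequality holds for Dirac masses and is preserved by rearrangements. Let $\nu'$ be obtained from $\nu$ by applying $\tau=\tau_{uv}$ with probability $p$, and put $Sg=(1-p)g+p\,g\circ\tau$. Then
\[
\Var_{\nu'}(g)=\Var_\nu(Sg)+p(1-p)\E_\nu(g\circ\tau-g)^2.
\]
Write $h(\eta,x,\beta)=g(\eta)-g(\eta^{x\to\beta})$ and $h'(\eta,x,\beta)=h(\tau\eta,\tau x,\beta)$. The corresponding gradient of $Sg$ is $(1-p)h+ph'$, while $\mathscr E_{\nu'}(g)=\E_\nu\sum[(1-p)h^2+ph'^2]$. Therefore
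\[
\mathscr E_{\nu'}(g)=\mathscr E_\nu(Sg)+p(1-p)\E_\nu\sum_x\sum_{\beta>\eta_x}(h-h')^2.
\]
Suppose that $\eta_u<\eta_v$, and take $x=u$, $\beta=\eta_v$. The word $\eta^{x\to\beta}$ is fixed by $\tau$, so $h-h'=g(\eta)-g(\tau\eta)$. The case $\eta_u>\eta_v$ is symmetric. Hence the last double sum is at least $(g\circ\tau-g)^2$, and the inequality passes from $\nu$ to $\nu'$.
\end{proof}

\subsection{Comparison with random transpositions}\label{sub:levels}
For $g\in L^2(\pi)$, let $\Q_g(x,y)=\|g\circ\tau_{xy}-g\|^2$. Decompose $L^2(\pi)$ into irreducible representations of the symmetric group, and say that a component has \emph{level} $j$ if the first row of its Young diagram has length $n-j$. We use three standard facts.

First, level $0$ consists of the constants, and by Young's rule only levels $j\leq(1-\rho)n$ occur. Second, by the branching rule, a component of level $j\geq1$ can be realized by functions
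\begin{equation}\label{eq:harm}
h:[n]^j\to\R\quad\text{that vanish on tuples with a repetition and sum to zero in each coordinate}.
\end{equation}
Third, $\sum_{x<y}(1-\tau_{xy})$ acts on a component as the scalar $\binom n2$ minus the sum of the contents of its diagram. At level $j$ this scalar lies between $j(n-j+1)$ and $2jn$. Thus
\begin{equation}\label{eq:mf}
4\rho j\|g\|^2\leq\frac1n\sum_{x,y}\Q_g(x,y)\leq8j\|g\|^2\qquad\text{for $g$ of level $j$}.
\end{equation}

The following lemma is due to Alon \cite{Alon} for levels $j\leq n/2$. We repeat his argument, which covers our range as well.

\begin{lemma}\label{lem:comp}
Let $W$ be a symmetric stochastic matrix whose second largest eigenvalue is at most $1-\gamma$, where $\gamma>0$. Then, for every $g\in L^2(\pi)$,
\[
\frac\gamma n\sum_{x,y}\Q_g(x,y)\lesssim\sum_{x,y}W(x,y)\Q_g(x,y).
\]
\end{lemma}

\begin{proof}
Let $P=e^{t(W-I)}$ with $t=\gamma^{-1}\log(4/\rho)$. The dynamical comparison principle \cite[Proposition 3]{HKS} states that
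\[
\sum_{x,y}P(x,y)\Q_g(x,y)\leq t\sum_{x,y}W(x,y)\Q_g(x,y)
\]
for all $t\geq0$ and all functions on the symmetric group, hence in every unitary representation. By \eqref{eq:mf}, it suffices to prove $\sum P\Q_h\geq2\rho j\|h\|^2$ for $h$ as in \eqref{eq:harm}.

Fix all coordinates of $h$ but one, and call the resulting function $\psi$. It has sum zero, so
\[
\tfrac12\sum_{x,y}P(x,y)(\psi(x)-\psi(y))^2\geq(1-\rho/4)\|\psi\|_2^2.
\]
Sum over the $j$ choices of the free coordinate and over the values of the others. The terms in which neither $x$ nor $y$ is one of the fixed values contribute at most $\frac14\sum P\Q_h$. The other terms contribute at most
\[
\max_{|B|=j}\langle\mathbf 1_B,P\mathbf 1_B\rangle\,\|h\|^2\leq\Big(\frac{j^2}n+\frac{\rho j}4\Big)\|h\|^2.
\]
Hence $\frac14\sum P\Q_h\geq j(1-\rho/2-j/n)\|h\|^2\geq\frac12\rho j\|h\|^2$.
\end{proof}

\subsection{Fisher information}
For a density $f$, define
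\[
\varphi_f(x,y)=\Q_{\sqrt f}(x,y)\qquad\text{and}\qquad\I(f)=\frac1n\sum_{x,y}\varphi_f(x,y).
\]
For distinct $x,x',y$ we have $\tau_{x'y}=\tau_{xx'}\tau_{xy}\tau_{xx'}$. Consequently, for all $x,x',y$,
\begin{equation}\label{eq:tri}
\sqrt{\varphi_f(x',y)}\leq\sqrt{\varphi_f(x,y)}+2\sqrt{\varphi_f(x,x')}.
\end{equation}
The function $(\sqrt u-\sqrt v)^2$ is jointly convex, so every shuffle satisfies
\begin{equation}\label{eq:conv}
\varphi_{Mf}(x,y)\leq\E\,\varphi_f(\sigma^{-1}x,\sigma^{-1}y),\qquad\text{and in particular}\qquad\I(Mf)\leq\I(f).
\end{equation}
Finally, if $f_t>0$ evolves by stirring with rates $c$, then $(u-v)\log(u/v)\geq4(\sqrt u-\sqrt v)^2$ gives
\begin{equation}\label{eq:prod}
-\frac{d}{dt}\Ent(f_t)\geq\sum_{x,y}c(x,y)\varphi_{f_t}(x,y).
\end{equation}

Let $N_s$ denote stirring for time $s$ with all rates equal to $1/n$. It is admissible and it commutes with every shuffle. By \eqref{eq:conv} and \eqref{eq:prod},
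\begin{equation}\label{eq:noise1}
\I(N_{2s}f)\leq\frac1s\Ent(N_sf).
\end{equation}
We also have
\begin{equation}\label{eq:noise2}
\|N_sf-f\|_{\TV}\leq\min\Big\{\sqrt{s\I(f)},\ \frac{ns}2\Big\}.
\end{equation}
The second bound is the expected number of swaps. For the first, let $\sigma$ be the shuffle behind $N_s$. By Cauchy--Schwarz, the left side is at most $\E\|\sqrt f\circ\sigma-\sqrt f\|$, whose square is at most $2\langle\sqrt f,(I-N_s)\sqrt f\rangle\leq s\I(f)/2$.

\subsection{A varentropy bound}
From now on, $L(s)=\log(e/s)$.

\begin{lemma}\label{lem:varent}
Let $f_0$ be an admissible law with $\|f_0-\pi\|_{\TV}\leq1-\e$. Then, for every $s\in[n^{-2},1]$,
\[
\Ent(N_sf_0)\lesssim1+L(s)\sqrt{\I(N_sf_0)}.
\]
\end{lemma}

\begin{proof}
Let $f=N_sf_0>0$ and let $\nu$ be the corresponding law. We start with the reverse Pinsker argument of \cite{Sa1}. Since $\sum_\eta\min\{\nu(\eta),\pi(\eta)\}\geq\e$ and $\pi(f>2/\e)\leq\e/2$, we have $\nu(f\leq2/\e)\geq\e/2$. Hence
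\[
\Ent(f)=\E_\nu\log f\leq\log(2/\e)+\sqrt{(2/\e)\Var_\nu(\log f)}.
\]
It remains to prove that $\Var_\nu(\log f)\lesssim1+L(s)^2\I(f)$.

Fix colors $\alpha<\beta$. Sample $\eta\sim\nu$, choose a uniform position $X$ of color $\alpha$, and put $\xi=\eta^{X\to\beta}$. Below, $x$ and $y$ range over the $k_\beta+1$ positions of color $\beta$ in $\xi$. With respect to the uniform measure on its possible values, $\xi$ has density $\bar f(\xi)=\avg_xf(\xi^{x\to\alpha})$. Moreover,
\[
\P(X=x\mid\xi)=\frac{r_x}{k_\beta+1},\qquad\text{where}\quad r_x=\frac{f(\xi^{x\to\alpha})}{\bar f(\xi)}\leq n.
\]
Different pairs $(\alpha,\beta)$ give disjoint sets of words $\xi$. We may therefore apply Lemma \ref{lem:poinc} to a function that equals $\log f$ on $\Omega$ and $\log\bar f$ on each of these sets. This gives
\begin{equation}\label{eq:var1}
\Var_\nu(\log f)\leq\sum_{\alpha<\beta}k_\alpha\,\E\avg_xr_x\log^2r_x.
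\end{equation}
If $0\leq r\leq R$ and $R\geq1$, then $r\log^2r\lesssim(1+\log R)^2(\sqrt r-1)^2$. Since $\avg_xr_x=1$, we have $\avg_x(\sqrt{r_x}-1)^2\leq\avg_{x,y}(\sqrt{r_x}-\sqrt{r_y})^2$. Also,
\[
k_\alpha\,\E\avg_{x,y}(\sqrt{r_x}-\sqrt{r_y})^2=\frac1{k_\beta+1}\,\E_\pi\sum_{\substack{x,y\in[n]\\ \eta_x=\alpha,\ \eta_y=\beta}}\Big(\sqrt{f(\tau_{xy}\eta)}-\sqrt{f(\eta)}\Big)^2\leq\frac{\I(f)}\rho.
\]
Thus the words $\xi$ with $\max_xr_x\leq R$ contribute $\lesssim(1+\log R)^2\I(f)$ to \eqref{eq:var1}. If $s\leq n^{-1/2}$, we take $R=n$ and the proof is complete.

Suppose that $s>n^{-1/2}$, and let $m=\rho^2sn/4$. Let $\zeta$ be the arrangement before $N_s$ is applied. Given $\zeta$, the law of $(\xi,X)$ is invariant under the permutations that fix $\zeta$. So, given $(\zeta,\xi)$, the law of $X$ is constant on each of the classes
\[
\{x:\ \zeta_x=\alpha',\ \xi_x=\beta\},\qquad\alpha'\in[q].
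\]
Let $\mathcal B$ be the event that one of these classes has fewer than $m$ elements. Then
\[
\P(X=x\mid\xi)\leq\frac1m+\P(\mathcal B\mid\xi).
\]
Condition on $\zeta$, and let $Y$ count the positions with $\zeta_x=\alpha'$ and $\eta_x=\beta$. It is at most the size of the corresponding class. Each position has color $\beta$ in $\eta$ with probability at least $(1-e^{-s})\rho$, so $\E Y\geq2m$. Apply Lemma \ref{lem:neg} to the cards whose color is not $\beta$, and expand the exponential as a sum over subsets. This yields $\E e^{-Y}\leq\exp(-(1-e^{-1})\E Y)$, and hence $\P(\mathcal B)\leq qe^{-m/4}$.

By Markov's inequality, outside a set of words $\xi$ of probability at most $qme^{-m/4}$ we have $\max_xr_x\leq2n/m=8/(\rho^2s)$. The exceptional words contribute $\lesssim n(\log n)^2me^{-m/4}\lesssim1$ to \eqref{eq:var1}, because $m\gtrsim\sqrt n$. The others contribute $\lesssim L(s)^2\I(f)$.
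\end{proof}

\section{Proof of Theorem \ref{main}}

The four subsections below correspond to the four steps of the outline.

\subsection{From entropy loss to Fisher information}

\begin{proposition}\label{prop:reg}
Let $M$ be an admissible shuffle with depth at most $D$ and gap $\gamma$. Then, for every density $f$,
\[
\gamma\,\I(Mf)\lesssim K\big(\Ent(f)-\Ent(Mf)\big).
\]
\end{proposition}

\begin{proof}
We may assume that $\gamma>0$ and, by continuity, that $f>0$. The matrix $UU^\T$ is symmetric and stochastic, with second eigenvalue $(1-\gamma)^2$. Write $\langle b,\varphi\rangle=\sum_{x,y}b(x,y)\varphi(x,y)$. By Lemma \ref{lem:comp}, it suffices to show that
\begin{equation}\label{eq:goal}
\langle UU^\T,\varphi_{Mf}\rangle\lesssim K\big(\Ent(f)-\Ent(Mf)\big).
\end{equation}
As the shuffle proceeds, let $f_t$ be the current density and $V_t$ the one-card matrix of the operations performed so far. Put $\varphi=\varphi_{f_t}$ and $a=V_tV_t^\T$. The matrix $a$ is symmetric and doubly stochastic. It starts at the identity, where $\varphi$ vanishes, and it ends at $UU^\T$. We will follow $\langle\Phi(a),\varphi\rangle$, where $\Phi$ is a smooth convex function with $\Phi(0)=0$, applied entrywise. This quantity starts at $0$ and is not changed by rearrangements.

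\smallskip
\noindent{\it A differential inequality.} Consider stirring with rates $c$. Let $\Delta\psi(x)=\sum_{x'}c(x,x')(\psi(x')-\psi(x))$, and let $\Delta_1,\Delta_2$ denote $\Delta$ acting on the first and second variable. Then
\[
\partial_ta=(\Delta_1+\Delta_2)a\qquad\text{and}\qquad\partial_t\varphi\leq(\Delta_1+\Delta_2)\varphi+2c\varphi,
\]
where $c\varphi$ is the entrywise product. Off the diagonal, the right side of the second formula is the generator of two stirred cards applied to $\varphi$, so the inequality follows from \eqref{eq:conv}. On the diagonal, the left side is zero and the right side is nonnegative.

Let $b=\Phi(a)$. In sums over $x,x',y$ we abbreviate
\[
a=a(x,y),\quad a'=a(x',y),\quad\delta=a'-a,
\]
and similarly for $b,b',\varphi,\varphi'$. We also put $\mu=\min\{\varphi,\varphi'\}$ and $\ell=\varphi(x,x')$. By \eqref{eq:tri},
\begin{equation}\label{eq:incr}
|\varphi'-\varphi|\leq4\sqrt{\mu\ell}+4\ell.
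\end{equation}
We have $\partial_tb=(\Delta_1+\Delta_2)b-R-R^\T$, where
\[
R(x,y)=\sum_{x'}c(x,x')\big[\Phi(a')-\Phi(a)-\Phi'(a)\delta\big]
\]
is a sum of nonnegative terms. Symmetrizing in $x$ and $x'$ gives
\begin{gather*}
2\langle R,\varphi\rangle\geq\sum_{x,x',y}c(x,x')\,\delta\big(\Phi'(a')-\Phi'(a)\big)\mu,\\
4\langle\Delta_1b,\varphi\rangle=-2\sum_{x,x',y}c(x,x')(b'-b)(\varphi'-\varphi).
\end{gather*}
Since $\Delta_1,\Delta_2$ are self-adjoint and $b,\varphi$ are symmetric, we conclude that
\begin{equation}\label{eq:diff}
\frac d{dt}\langle b,\varphi\rangle\leq\sum_{x,x',y}c(x,x')\Big[2|b'-b||\varphi'-\varphi|-\delta\big(\Phi'(a')-\Phi'(a)\big)\mu\Big]+2\langle b,c\varphi\rangle.
\end{equation}

\smallskip
\noindent{\it The bound with $K=\log n$.} By approximation, we may assume that all rounds are stirring rounds. Let $\Lambda=\log(1+n)$ and define $\Phi$ by
\[
\Phi(0)=0,\qquad\Phi'(u)=1+\frac{\log(1+nu)}\Lambda.
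\]
On $[0,1]$ we have $1\leq\Phi'\leq2$ and $\Phi''(u)=1/(\Lambda(u+1/n))$. Put $w=a+a'+1/n$. By \eqref{eq:incr}, the bracket in \eqref{eq:diff} is at most
\[
16|\delta|\sqrt{\mu\ell}+16|\delta|\ell-\frac{\delta^2\mu}{\Lambda w}\leq64\Lambda w\ell+16|\delta|\ell.
\]
Now $\sum_yw=3$, $\sum_y|\delta|\leq2$ and $b\leq2$. Therefore
\[
\frac d{dt}\langle b,\varphi\rangle\leq(192\Lambda+36)\langle c,\varphi\rangle.
\]
Integrating, and using \eqref{eq:prod} and $b\geq a$, we obtain \eqref{eq:goal} with $\log n$ in place of $K$.

\smallskip
\noindent{\it The bound with $K=D$.} Suppose that $D<\infty$ and take $\Phi(u)=u$. The bracket in \eqref{eq:diff} is at most $(a+a')(\mu/D+16D\ell+8\ell)$. Since $(a+a')\mu\leq a\varphi+a'\varphi'$ and the rows of $c$ have sum at most one,
\[
\frac d{dt}\langle a,\varphi\rangle\leq\frac2D\langle a,\varphi\rangle+50D\langle c,\varphi\rangle.
\]
Let $J$ be the value of $\langle a,\varphi\rangle$ at the start of a round, and let $E$ be the entropy lost in that round. For a stirring round, \eqref{eq:prod} now gives
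\begin{equation}\label{eq:round}
\langle a_t,\varphi_t\rangle\leq e^{2/D}(J+50DE)\qquad(0\leq t\leq1).
\end{equation}

For a pile round, let $a^+$ and $\varphi^+$ be the values at its end. We first stir for a time $t\in[0,1]$, with $c(x,x')=1/|B|$ for distinct $x,x'$ in the same pile $B$, and only then shuffle the piles. This does not change the outcome of the round. The stirring loses entropy at most $E$, so \eqref{eq:round} still holds.

The function $\varphi^+$ is constant on $B\times B'$ for any piles $B,B'$, and it vanishes when $B=B'$. Hence $\langle a^+,\varphi^+\rangle=\langle a_t,\varphi^+\rangle$. For $x\in B$ and $y\in B'\neq B$, we use \eqref{eq:conv}, and then \eqref{eq:tri} twice:
\begin{align*}
\varphi^+(x,y)&\leq\avg_{x'\in B,\,y'\in B'}\varphi_t(x',y')\\
&\leq\Big(1+\frac1D\Big)\varphi_t(x,y)+16D\Big(\avg_{x'\in B}\varphi_t(x,x')+\avg_{y'\in B'}\varphi_t(y,y')\Big).
\end{align*}
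It follows that $\langle a^+,\varphi^+\rangle\leq(1+1/D)\langle a_t,\varphi_t\rangle+32D\langle c,\varphi_t\rangle$. Averaging over $t\in[0,1]$, and using \eqref{eq:prod} and \eqref{eq:round}, we get
\[
\langle a^+,\varphi^+\rangle\leq e^{3/D}(J+82DE).
\]
By \eqref{eq:round}, this bound holds at the end of a stirring round too. Iterating over at most $D$ rounds proves \eqref{eq:goal} with $D$ in place of $K$.
\end{proof}

\subsection{Contraction in $L^2$}

\begin{proposition}\label{prop:gap}
There is $\kappa=\kappa(\rho)>0$ such that, for $M$ as in Proposition \ref{prop:reg} and every $g$ with $\E_\pi g=0$,
\[
\|Mg\|\leq\exp\Big(-\frac{\kappa\gamma}{\log(2K)}\Big)\|g\|.
\]
\end{proposition}

\begin{proof}
We may assume that $\gamma>0$. Since $M$ preserves each irreducible component, we may also assume that $g$ lies in one of them, of level $j\geq1$. Apply Proposition \ref{prop:reg} to $f=1+ug$, divide by $u^2$ and let $u\to0$. Together with \eqref{eq:mf}, this gives
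\[
\gamma j\|Mg\|^2\lesssim K\big(\|g\|^2-\|Mg\|^2\big).
\]
This proves the claim if $j>K/(16\log(2K))$. In the remaining case,
\begin{equation}\label{eq:smallj}
j\log(2j)\leq\frac1{16}\log n.
\end{equation}

Let $\lambda$ be the norm of $M$ on the component, and let $m=\lceil\gamma^{-1}\log n\rceil$. The shuffle $A=(M^*M)^m$ is admissible. Its one-card matrix $V=(U^\T U)^m$ has norm at most $n^{-2}$ on vectors of sum zero, so its entries are at most $2/n$. Choose $h$ as in \eqref{eq:harm} with $Ah=\lambda^{2m}h$ and $\|h\|_\infty=1$. In the rest of this proof, norms and inner products on $[n]^j$ refer to the uniform probability measure.

By Lemma \ref{lem:neg}, the transition probabilities of $A$ between tuples without repetitions are at most $(2j/n)^j$. Evaluating $Ah$ at a point where $|h|=1$ gives
\begin{equation}\label{eq:flat}
\lambda^{2m}\leq(2j)^j\|h\|.
\end{equation}
We claim that every admissible $A$, with one-card matrix $V$, satisfies
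\begin{equation}\label{eq:duhamel}
\big|\langle h,Ah\rangle-\langle h,V^{\otimes j}h\rangle\big|\leq\frac{j^2}{2\sqrt n}.
\end{equation}
Suppose for now that this holds. Since $\|V^{\otimes j}h\|\leq n^{-2}$, we get $\lambda^{2m}\|h\|^2\leq j^2/\sqrt n$. By \eqref{eq:flat} and \eqref{eq:smallj},
\[
\lambda^{6m}\leq(2j)^{4j}n^{-1/2}\leq n^{-1/4}.
\]
As $m\leq2\gamma^{-1}\log n$, this yields $\lambda\leq e^{-\gamma/48}$, which is enough.

To prove \eqref{eq:duhamel}, we may assume that $j\geq2$ and that $A=S_N\cdots S_1$ is a product of lazy swaps and rearrangements. Let $U_i$ be the one-card matrix of $S_i$, and let $V_i=U_i\cdots U_1$. Telescoping gives
\[
\langle h,(A-V^{\otimes j})h\rangle=\sum_i\big\langle G_i,(S_i-U_i^{\otimes j})F_i\big\rangle,\qquad G_i=(S_N\cdots S_{i+1})^*h,\quad F_i=V_{i-1}^{\otimes j}h.
\]
Each $G_i$ is bounded by $1$ and vanishes on tuples with a repetition. Rearrangements contribute nothing.

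Suppose that $S_i$ swaps $u$ and $v$ with probability $p_i$, and put $\delta_i=\mathbf 1_u-\mathbf 1_v$. At a tuple without repetitions, $(S_i-U_i^{\otimes j})F_i$ vanishes unless the tuple contains both $u$ and $v$. There are fewer than $j^2$ choices for the two coordinates that hold them. Fix one choice. For $z\in[n]^{j-2}$, let $F_i^z$ and $h^z$ be the $n\times n$ matrices obtained by setting the other coordinates equal to $z$. At the tuple in question, a direct computation gives
\[
\big|(S_i-U_i^{\otimes j})F_i\big|=p_i(1-p_i)\big|\delta_i^\T F_i^z\delta_i\big|.
\]
Since $V_{i-1}$ is doubly stochastic,
\[
\sum_z\big|\delta_i^\T F_i^z\delta_i\big|\leq\sum_z\big|\delta_i^\T V_{i-1}h^zV_{i-1}^\T\delta_i\big|.
\]
For $\psi\in\R^n$ we have $\|U_i\psi\|_2^2=\|\psi\|_2^2-2p_i(1-p_i)(\delta_i^\T\psi)^2$, and therefore
\[
\sum_ip_i(1-p_i)(\delta_i^\T V_{i-1}\psi)^2\leq\tfrac12\|\psi\|_2^2.
\]
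By the singular value decomposition of $h^z$ and Cauchy--Schwarz, $\sum_ip_i(1-p_i)|\delta_i^\T V_{i-1}h^zV_{i-1}^\T\delta_i|$ is at most half the trace norm of $h^z$. The entries of $h^z$ are bounded by $1$, so its trace norm is at most $n^{3/2}$. Altogether, the left side of \eqref{eq:duhamel} is at most $n^{-j}\cdot j^2\cdot n^{j-2}\cdot n^{3/2}/2$, as claimed.
\end{proof}

\subsection{Getting to entropy $O(K^{2/3}/\log(2K))$}
We return to the setting of Theorem \ref{main}. Let $f_t$ be the density at time $t$, started from $\eta$, and suppose that $d_\eta(t_0)\leq1-\e$. Choose times $t_0<t'<t''$ such that the sum of the gaps over each of $(t_0,t']$ and $(t',t'']$ lies in $[K^{2/3},K^{2/3}+1)$. This is possible because $\gamma_t\leq1$.

\begin{proposition}\label{prop:ent}
There is a density $\tilde f$ with
\[
\|\tilde f-f_{t''}\|_{\TV}\leq\frac\e2\qquad\text{and}\qquad\Ent(\tilde f)\lesssim\frac{K^{2/3}}{\log(2K)}.
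\]
\end{proposition}

\begin{proof}
If $n$ is bounded in terms of $\e$ and $\rho$, take $\tilde f=f_{t''}$. We therefore assume that $n$ is large. Let $\theta=K^{1/3}$. In this proof $s$ ranges over the powers of two in $[n^{-2},1]$, the smallest of which is denoted by $s_*$. Put
\[
H_t(s)=\Ent(N_sf_t)\qquad\text{and}\qquad I_t(s)=\I(N_sf_t).
\]
Since $N_s$ commutes with the shuffles, $N_sf_t$ follows the same evolution as $f_t$. In particular, both quantities are nonincreasing in $t$. For $t\geq t_0$, Lemma \ref{lem:varent} gives
\begin{equation}\label{eq:HI}
H_t(s)\lesssim1+L(s)\sqrt{I_t(s)}.
\end{equation}

We first bound the entropy at time $t_0$. Let $u(s)=sH_{t_0}(s)/L(s)^2$. By \eqref{eq:noise1} and \eqref{eq:HI}, $u(2s)\lesssim1+\sqrt{u(s)}$. Also, $u(s_*)\lesssim1$, since every density has entropy at most $n\log q$. By induction, $u$ is bounded, that is,
\[
H_{t_0}(s)\lesssim\frac{L(s)^2}s.
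\]

Proposition \ref{prop:reg} gives $\gamma_tI_t(s)\lesssim K(H_{t-1}(s)-H_t(s))$. We sum this over each of the two time intervals and use the monotonicity of $I_t$ to get
\[
I_{t'}(s)\lesssim\theta H_{t_0}(s)\qquad\text{and}\qquad I_{t''}(s)\lesssim\theta H_{t'}(s).
\]
Alternating these bounds with \eqref{eq:HI}, we obtain in turn
\begin{align*}
I_{t'}(s)&\lesssim\theta L(s)^2s^{-1},& H_{t'}(s)&\lesssim\theta^{1/2}L(s)^2s^{-1/2},\\
I_{t''}(s)&\lesssim\theta^{3/2}L(s)^2s^{-1/2},& H_{t''}(s)&\lesssim\theta^{3/4}L(s)^2s^{-1/4}.
\end{align*}

The bound on $I_{t''}(s)$ is good enough to remove the noise. Indeed, for any dyadic $s_0\in[s_*,1]$, \eqref{eq:noise2} gives
\[
\|N_{s_0}f_{t''}-f_{t''}\|_{\TV}\leq\frac1n+\sum_{s_*\leq s<s_0}\sqrt{sI_{t''}(s)}\lesssim\frac1n+\theta^{3/4}L(s_0)s_0^{1/4}.
\]
Choose $s_0$ within a factor two of $\omega\theta^{-4}$, where $\omega=\omega(\e,\rho)>0$ is small. For large $n$ we have $s_0\geq s_*$, and the distance above is at most $\e/2$. The density $\tilde f=N_{s_0}f_{t''}$ then satisfies
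\[
\Ent(\tilde f)\lesssim\theta^{7/4}\log^2(2\theta)\lesssim\frac{\theta^2}{\log(2K)}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main} and its corollaries}

\begin{proof}[Proof of Theorem \ref{main}]
For $C\geq4$, the times $t'<t''\leq t_1$ above exist, and
\[
\Gamma:=\sum_{t''<t\leq t_1}\gamma_t\geq(C-4)K^{2/3}.
\]
Let $\tilde f$ be given by Proposition \ref{prop:ent}, and put $\lambda=4(\Ent(\tilde f)+1)/\e$. Since $\E_\pi\tilde f(\log\tilde f)_+\leq\Ent(\tilde f)+1$, the law $\tilde f$ gives mass at most $\e/4$ to the set $\{\tilde f>e^\lambda\}$. The truncation $g=\tilde f\mathbf 1_{\{\tilde f\leq e^\lambda\}}$ satisfies $\|g\|^2\leq e^\lambda$.

Let $M$ be the composition of the shuffles in $(t'',t_1]$. Applying Proposition \ref{prop:gap} to each of them, starting from $g-\E_\pi g$, we get
\[
d_\eta(t_1)\leq\frac\e2+\|M\tilde f-\pi\|_{\TV}\leq\frac\e2+\frac\e4+\frac12\exp\Big(\frac\lambda2-\frac{\kappa\Gamma}{\log(2K)}\Big).
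\]
Since $\lambda\lesssim K^{2/3}/\log(2K)$, the right side is at most $\e$ when $C$ is large enough.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hom}]
The window bound and (i) follow at once from Theorem \ref{main}. If $U$ is normal, there is a nonzero $\psi\in\mathbb C^n$ of sum zero with $U^\T\psi=\lambda\psi$ and $|\lambda|=1-\gamma$. The statistic $Z(\eta)=\sum_{x:\eta_x=1}\psi(x)$ is not identically zero, and it satisfies $\E_\pi Z=0$ and $\E Z(\sigma\eta)=\lambda Z(\eta)$. Starting from a maximizer of $|Z|$, we see that
\[
\max_\eta d_\eta(t)\geq\tfrac12(1-\gamma)^t.
\]
Suppose that $\tmix(1/4)\to\infty$ while $\gamma\,\tmix(1/4)$ stays bounded along a subsequence. Then $\gamma\to0$ along it, and $\gamma\,\tmix(\e)\geq(1-o(1))\log(1/(2\e))$ for every $\e$. This rules out cutoff and proves (ii).

In case (iii), the orthogonal projection onto the eigenspace of $\lambda$ has constant diagonal. Applying it to a Gaussian vector shows that we can choose $\|\psi\|_2=1$ and $\|\psi\|_1\gtrsim\sqrt n$. The $k_1$ largest entries of a real vector $v$ of sum zero add up to at least $\rho\|v\|_1/2$. Applying this to the real or imaginary part of $\psi$, we find $\eta$ with $|Z(\eta)|\gtrsim\sqrt n$.

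By Lemma \ref{lem:poinc}, $Z$ has variance at most $q$ under every admissible law. This includes $\pi$, which is produced by a round with a single pile. Chebyshev's inequality now shows that $d_\eta(t)>1/4$ as long as $(1-\gamma)^t\sqrt n$ exceeds a large constant. Since $\gamma$ is bounded away from $1$, it follows that $\gamma\,\tmix(1/4)$ is at least a constant multiple of $\log n$. The window is $O((\log n)^{2/3}/\gamma)$, so there is cutoff.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:deck}]
Color each card according to its initial pile. From the first step on, the law of the deck is invariant under relabeling the cards within each color. The distance of the whole deck from uniformity therefore equals that of the colored deck. Each step has depth two, and Theorem \ref{main} applies.
\end{proof}

\end{document}
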